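# The 4/3 law for volume entropy in higher rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(M,g_0)$ be a closed locally symmetric manifold of noncompact type. We determine the leading behavior of the volume entropy near $g_0$. In rank one the entropy is a smooth function of the metric. We show that in higher rank it has a cusp: along $g_0+\varepsilon q$, the term after the first variation has order $|\varepsilon|^{4/3}$, and its coefficient is the ground state energy of a directed polymer in a maximal flat.

For every irreducible symmetric space of rank at least two, we prove that the cusp occurs in every nontrivial direction. We also prove a local stability inequality for the minimal entropy problem with the optimal exponent $4/3$. The proofs use a coercive tensor tomography theorem for the geodesics of maximal volume growth.

## 1. Introduction

The volume entropy of a closed Riemannian $n$-manifold $(M,g)$ and its scale invariant normalization are
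$$h(g)=\lim_{R\to\infty}\frac1R\log \mathrm{Vol}\,B_{\tilde g}(o,R),\qquad \mathrm{Ent}(g)=h(g)^n\,\mathrm{Vol}(M,g),$$
where the balls lie in the universal cover [Ma]. The minimal entropy conjecture predicts that a locally symmetric metric minimizes $\mathrm{Ent}$ whenever $M$ carries one of noncompact type [BCG2, Open Question 5].

**Theorem 1** (Minimal entropy rigidity [BCG1, CF]; see also [R]). *If $M$ is locally a product of one or more negatively curved symmetric spaces of dimension at least $3$, then $\mathrm{Ent}$ is minimized by a locally symmetric metric, uniquely up to isometry and scale.*

Products of hyperbolic planes are studied in [Me], and minimality within the conformal class holds in every rank [Kn]. Song [So] proved that almost minimizing metrics in rank one approach the model after small sets are removed. Jang [J] proved a weaker statement for products and showed that Song's statement fails there. His counterexample uses the concentration of volume growth in a single direction of the Weyl chamber.

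We ask how fast the entropy grows when one leaves the symmetric metric. In rank one it grows at most quadratically, because of the following theorem.

**Theorem 2** (Smoothness of entropy [KKPW, Ma]). *The volume entropy is $C^\infty$ along smooth families of negatively curved metrics.*

The second variation at a hyperbolic metric was computed by Flaminio [F]. Our first result shows that the growth in higher rank is much faster.

Call a symmetric $2$-tensor $q$ *normalized* if $\operatorname{div}q=0$ and $\int_M\operatorname{tr}q=0$ with respect to $g_0$. By the slice theorem [E, CDS], every metric near $g_0$ becomes $g_0+q$, with $q$ small and normalized, after a diffeomorphism and a rescaling. All tensors below are smooth.

**Theorem A.** *Let $(M,g_0)$ be a closed manifold covered by an irreducible symmetric space of noncompact type and rank at least $2$. There are $m\in\mathbb N$ and $c,C,\varepsilon_0>0$ such that every normalized $q$ with $\|q\|_{C^m}\le\varepsilon_0$ satisfies*
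$$c\,\|q\|_{H^{-1/2}}^{4/3}\ \le\ \mathrm{Ent}(g_0+q)-\mathrm{Ent}(g_0)\ \le\ C\,\|q\|_{C^m}^{4/3}.$$

Thus an entropy deficit $\delta$ controls the metric to order $\delta^{3/4}$, whereas in rank one nothing better than $\delta^{1/2}$ is possible. There is no restriction on the dimension, so $\mathrm{SL}_3(\mathbb R)/\mathrm{SO}(3)$ is included. By interpolation, for any $p>4/3$ the left side may be replaced by $c\|q\|_{C^2}^p$, with $m$ depending on $p$.

The next theorem takes the place of the second variation formula. Let $S_\rho M$ be the set of unit vectors whose Weyl chamber direction is that of $\rho$, the half sum of the positive roots. Let $\bar q$ be the mean of $\frac12q(v,v)$ over $S_\rho M$.

**Theorem B.** *Let $(M,g_0)$ be any closed locally symmetric manifold of noncompact type. For every symmetric $2$-tensor $q$,*
$$\frac{h(g_0+\varepsilon q)}{h(g_0)}=1-\varepsilon\bar q+\mathcal E(q)\,|\varepsilon|^{4/3}+o(|\varepsilon|^{4/3}),$$
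*where $\mathcal E(q)\in[0,\infty)$ is given by the Gaussian variational formula (3.4).*

**Theorem C.** *Suppose in addition that $M$ has rank at least $2$ and is not finitely covered by a Riemannian product. Then $\mathcal E(q)=0$ if and only if $(q-\mathcal L_\eta g_0)(v,v)$ is constant on $S_\rho M$ for some smooth vector field $\eta$. If the universal cover is irreducible, this means that $q-\mathcal L_\eta g_0$ is a constant multiple of $g_0$.*

**Corollary D.** *A closed locally symmetric manifold of noncompact type has rank one if and only if $\varepsilon\mapsto h((1+\varepsilon\varphi)g_0)$ is twice differentiable at $0$ for every smooth function $\varphi$.*

These results concern metrics near $g_0$. They do not settle the global minimal entropy conjecture.

The exponent has a simple explanation. A path of length $T$ in a flat can move sideways by one unit at a cost of order $1/T$. By mixing, this changes its perturbed length by a random amount of order $\varepsilon\sqrt T$. The two effects balance at $T=\varepsilon^{-2/3}$, which saves $\varepsilon^{4/3}$ per unit length.

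This scaling was found by Kerstein and Ashurst [KA] for fronts in weakly random Euclidean media. Its description by a directed polymer is due to Mayo and Kerstein [MK]. Our setting presents three further difficulties. The metric is periodic rather than random. Entropy is an exponential moment of distances, so it sees exponentially rare geodesics. Finally, the limiting noise could be degenerate.

We exclude degeneracy by combining the Fourier method of Guillemin and Kazhdan [GK] with the harmonic polynomials of Kostant and Rallis [KR]. The resulting estimate is a higher rank counterpart of the coercivity of the variance used in [GKL].

Section 2 collects the results we quote. Section 3 constructs the limiting Gaussian field, and Section 4 proves Theorem B. Theorem C and Corollary D are proved in Section 5, and Theorem A in Section 6.

## 2. Preliminaries

Write $M=\Gamma\backslash X$ and $X=G/K$, where $G$ is the identity component of the isometry group and $K$ fixes $o$. Entropy is unchanged by finite covers, so we assume $\Gamma\subset G$.

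Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$, and let $\mathfrak a\subset\mathfrak p$ be maximal abelian, of dimension $r$. Let $K_0$ be its centralizer in $K$, with Lie algebra $\mathfrak k_0$. Let $N,N^-$ be the unipotent groups of the positive and negative roots. We write $kv$ for $\mathrm{Ad}(k)v$.

Put $h_0=h(g_0)$, define the unit vector $H\in\mathfrak a$ by $2\rho=h_0\langle H,\cdot\rangle$, and put $a_t=e^{tH}$. Then $\alpha(H)>0$ for all positive roots $\alpha$. In polar coordinates $ke^Zo$, $Z\in\mathfrak a^+$, the volume density is at most $Ce^{h_0\langle H,Z\rangle}$. It is comparable to this away from the walls.

Let $Y=\Gamma\backslash G$, and let $\mathbb E$ denote integration against its Haar probability measure. Put $\pi(g)\psi(y)=\psi(yg)$. Elements of $\mathfrak g$ act on $Y$ as vector fields. A tensor $q$ gives bilinear forms $q_y$ on $\mathfrak p$ with $q_{yk}(v,v)=q_y(kv,kv)$. Throughout,
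$$f(y)=\tfrac12q_y(H,H)-\bar q.$$
This function is right $K_0$-invariant and has mean zero.

**Mixing and equidistribution** [KM, §2.4], [KS], [KMi]. There is $l\in\mathbb N$ such that, for $\psi,\psi'$ of mean zero,
$$|\langle\pi(a_t)\psi,\psi'\rangle|\le Ce^{-c|t|}\|\psi\|_{C^l}\|\psi'\|_{C^l}.\tag{2.1}$$
For irreducible $\Gamma$, the strong spectral gap gives the same bound for every $\pi(e^Z)$, $Z\in\mathfrak a$, with $|Z|$ in place of $|t|$. For reducible $\Gamma$, (2.1) follows by taking products.

Fix a smooth compactly supported probability density $\chi$ on $N^-$. Then, for $\tau\ge0$,
$$\mathsf A_\tau\psi(y):=\int_{N^-}\psi(ya_{-\tau}ua_\tau)\chi(u)\,du=\mathbb E\psi+O(e^{-c\tau}\|\psi\|_{C^l}).\tag{2.2}$$

**The variance.** On smooth functions of mean zero define
$$\sigma(\psi,\psi')=\int_{\mathbb R}\langle\pi(a_t)\psi,\psi'\rangle\,dt,\qquad\sigma^2(\psi)=\sigma(\psi,\psi).$$
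By (2.1),
$$\Big\|\int_0^L\pi(a_t)\psi\,dt\Big\|_2^2=L\sigma^2(\psi)+O(\|\psi\|_{C^l}^2).\tag{2.3}$$
Thus $\sigma$ is positive semidefinite. It is preserved by $\pi(e^Z)$, so
$$\Sigma(w)=\sigma(\pi(e^w)f,f),\qquad w\in\mathfrak a,$$
is a smooth function of positive type. If $\Gamma$ is irreducible, then $\Sigma(w)\to0$ as $w\to\infty$ in $H^\perp$.

**Root triples.** Choose an orthogonal basis of each positive root space. Each basis vector determines a copy of $\mathfrak{sl}_2(\mathbb R)$ with elements $H_\alpha\in\mathfrak a$, $P\in\mathfrak p$, $\Theta\in\mathfrak k$ corresponding to
$$\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$
It commutes with $\ker\alpha$, and $H=\frac12\alpha(H)H_\alpha+H'$ with $H'\in\ker\alpha$.

The elements $\Theta$ and $\mathfrak k_0$ span $\mathfrak k$. We will use the following consequence.

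(F) *If $\phi$ is annihilated by $\mathfrak k_0$ and by a nonzero polynomial in each $\Theta$, then $\mathcal U(\mathfrak k)\phi$ is finite dimensional.*

Indeed, the symbols of the annihilator of $\phi$ form an ideal of finite codimension in the symmetric algebra of $\mathfrak k$.

**Harmonic polynomials** [KR]. Let $\mathcal J$ be the algebra of $K$-invariant polynomials on $\mathfrak p$, and let $\mathcal J_+$ consist of those vanishing at $0$. The zero set of $\mathcal J_+$ is the nilpotent cone $\mathcal N\subset\mathfrak p_{\mathbb C}$. There is a graded $K$-stable space $\mathcal P$ of *harmonic* polynomials with $\mathbb C[\mathfrak p]=\mathcal J\otimes\mathcal P$. Restriction maps $\mathcal P$ bijectively onto the $K$-finite functions on the orbit $KH$, and injectively into the functions on $\mathcal N$.

Expand a polynomial that vanishes on $KH$ in a homogeneous basis of $\mathcal P$. Its coefficients in $\mathcal J$ vanish at $H$, so each nonzero one has degree at least $2$. This gives:

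(P) *The top homogeneous part of a polynomial vanishing on $KH$ vanishes on $\mathcal N$. If the polynomial has degree at most $2$, it is $K$-invariant.*

We also use that every nonzero element of $\mathcal N$ is $K_{\mathbb C}$-conjugate to some $x$ with $[[x,\bar x],x]=2x$ [Se].

## 3. The limiting Gaussian field

In this section we study the integrals of $f$ along parallel geodesics in a flat, and we define $\mathcal E(q)$.

### 3.1. Exponential moments

**Lemma 3.1.** *Let $\psi_t$, $0\le t\le L$, be a piecewise continuous family of real functions of mean zero with $\|\psi_t\|_{C^l}\le\lambda$. Put $S_t(y)=\int_0^t\psi_s(ya_s)\,ds$.*

1. *We have $\mathbb Ee^{S_L}\le e^{C\lambda^2L}$.*
2. *Suppose that $\lambda\le L^{-2/5}$, and that $[0,L]$ splits into a bounded number of intervals on which $\|\psi_t-\psi_s\|_{C^l}\le\lambda|t-s|/L$. Then, uniformly as $L\to\infty$,*
$$\log\mathbb Ee^{S_L}=\frac12\int_0^L\sigma^2(\psi_t)\,dt+o(1).$$

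*Proof.* (1) We may assume that $\lambda$ is small, since $|S_L|\le\lambda L$. Put $\Pi(t)=\mathbb Ee^{S_t}$ and $F(y)=e^{S_t(ya_{-t})}$, so that $\Pi'(t)=\mathbb E[\psi_tF]$.

For $u$ in a compact subset of $N^-$, the backward orbits of $y$ and $ya_{-\tau}ua_\tau$ are within $Ce^{-c(s-\tau)}$ of each other at time $-s\le-\tau$. So, for $\tau\ge1$, the values of $\log F$ at these two points differ by at most $C\lambda\tau$. Invariance of Haar measure gives
$$|\mathbb E[(\phi-\mathsf A_\tau\phi)F]|\le\|\phi\|_\infty(e^{C\lambda\tau}-1)\Pi(t).$$

Set $\phi_0=\psi_t$ and $\phi_{i+1}=\mathsf A_{B^i}\phi_i$, with $B$ a large constant. The norm of $\mathsf A_\tau$ on $C^l$ is at most $e^{C\tau}$. Hence (2.2) gives $\|\phi_{i+1}\|_\infty\le C\lambda e^{-cB^i/2}$. Summing over $\psi_t=\sum_i(\phi_i-\phi_{i+1})$, we obtain $|\Pi'|\le C\lambda^2\Pi$.

(2) The function $e^{S_{t-2\tau}(ya_{-t})}$ changes by a factor $1+O(e^{-c\tau})$ under $y\mapsto ya_{-\tau}ua_\tau$. So (2.2) gives
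$$\mathbb E\big[\phi(ya_t)e^{S_{t-2\tau}(y)}\big]=\big(\mathbb E\phi+O(e^{-c\tau}\|\phi\|_{C^l})\big)\Pi(t-2\tau).\tag{3.1}$$
Let $\ell=\log^2L$ and $\ell'=\log^4L$, and suppose $[t-2\ell',t]$ lies in one of the given intervals. We have
$$e^{S_t}=e^{S_{t-2\ell}}+e^{S_{t-2\ell'}}(S_t-S_{t-2\ell})+O(\lambda^2\ell\ell')e^{S_t}.$$
Multiply by $\psi_t(ya_t)$ and integrate. For the first term use (3.1) with $\tau=\ell$. For the second use it with $\tau=\ell'$ and
$$\phi=\psi_t\int_0^{2\ell}\pi(a_{-s})\psi_{t-s}\,ds.$$
Here $\|\phi\|_{C^l}\le e^{C\ell}$ and $\mathbb E\phi=\frac12\sigma^2(\psi_t)+O(\lambda^2/L)$. Since $\lambda^3\ell\ell'=o(1/L)$, we get
$$\Pi'/\Pi=\tfrac12\sigma^2(\psi_t)+o(1/L).$$
The remaining times have total length $O(\ell')$ and contribute $O(\lambda^2\ell')=o(1)$. ∎

### 3.2. The variational problem

Fix $R\ge1$. For a field $W$ on $[0,R]\times\mathfrak a$ with $W(0,\cdot)=0$, put
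$$\|W\|=\max_{j=0,1}\ \sup_{s\ne s',\,w}\frac{|\nabla^jW(s,w)-\nabla^jW(s',w)|}{|s-s'|^{1/3}(1+|w|)^{1/6}}.$$
For a path $w\in H^1([0,R],\mathfrak a)$ define
$$I(W,w)=W(R,w(R))-\int_0^R\langle\nabla W(s,w(s)),\dot w(s)\rangle\,ds,\qquad \mathcal A(W,w)=I(W,w)-\tfrac12\|\dot w\|_2^2.$$
If $W$ is smooth, then $I=\int_0^R(\partial_sW)(s,w(s))\,ds$.

Split $[0,R]$ into $J$ equal intervals and subtract from $W$ its initial value on each. This gives
$$|I|\le\|W\|(R/J)^{1/3}(1+\max|w|)^{1/6}(J+\|\dot w\|_1).$$
Take $J$ comparable to $1+\|\dot w\|_2$. For $|w(0)|\le2$ we obtain
$$|I|\le C_R\|W\|(1+\|\dot w\|_2)^{5/6},\qquad\mathcal A\le C_R(1+\|W\|)^{12/7}-\tfrac14\|\dot w\|_2^2.\tag{3.2}$$

Fix a lattice $\mathbb L\subset\mathfrak a$ of covering radius at most $1$, and set
$$\mathcal F_R=\sup_{w(0)=w(R)=0}\mathcal A,\qquad\mathcal G_R^z=\sup_{|w(0)|\le2,\ |w(R)-z|\le2}\mathcal A,\qquad\mathcal Z_{R,\kappa}=\sum_{z\in\mathbb L}e^{\kappa\mathcal G^z_R}\quad(0<\kappa\le1).$$
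By (3.2), $\mathcal F_R$ and $\mathcal Z_{R,\kappa}$ are continuous functions of $W$. For fixed $R,\kappa$, they are bounded in absolute value by $C\exp(C\|W\|^{12/7})$.

From now on, $W$ is the centered Gaussian field with covariance $\min(s,s')\Sigma(w-w')$. Approximation by Riemann sums gives
$$\mathbb E[I(W,w)I(W,w')]=\int_0^R\Sigma(w(s)-w'(s))\,ds.\tag{3.3}$$
The mean of $\mathcal F_R(W)$ is superadditive in $R$. We define
$$\mathcal E(q)=\lim_{R\to\infty}\frac{\mathbb E\mathcal F_R(W)}R=\sup_{R\ge1}\frac{\mathbb E\mathcal F_R(W)}R.\tag{3.4}$$
Its finiteness will follow from Section 4. The field $W$ arises as the limit of
$$W_T^y(s,w)=-T^{-1/2}\int_0^{sT}f(ye^{tH+w})\,dt,\qquad y\in Y.$$

**Lemma 3.2.** *As $T\to\infty$, the means of $\mathcal F_R(W_T)$ and $\mathcal Z_{R,\kappa}(W_T)$ converge to those of $\mathcal F_R(W)$ and $\mathcal Z_{R,\kappa}(W)$. For $m\ge l+r+3$, they are bounded uniformly over $T\ge1$ and $\|q\|_{C^m}\le1$.*

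*Proof.* Apply Lemma 3.1(1) to multiples of the $\mathfrak a$-derivatives of $f$. By invariance of Haar measure and the Sobolev inequality in $w$, every unit ball $B\subset\mathfrak a$ satisfies
$$\mathbb E\exp\big(c\|W_T(s,\cdot)-W_T(s',\cdot)\|^2_{C^2(B)}/|s-s'|\big)\le C.$$
Define $\|\cdot\|_*$ like $\|\cdot\|$, with $j\le2$ and exponents $2/5,1/7$ in place of $1/3,1/6$. Dyadic chaining in $s$ and a union bound over balls give
$$\mathbb E\exp(c_R\|W_T\|_*^2)\le C_R.$$
Bounded sets for $\|\cdot\|_*$ are precompact for $\|\cdot\|$, so the laws of $W_T$ are tight. Lemma 3.1(2) identifies the limit as $W$. The last estimate also gives uniform integrability, since $12/7<2$. ∎

**Lemma 3.3.** *We have $\mathcal E(q)=0$ if and only if $\Sigma$ is constant. Moreover,*
$$\log\mathbb E\mathcal Z_{R,\kappa}(W)\le\kappa(R+2)\mathcal E(q)+\tfrac12\kappa^2R\,\Sigma(0)+C\log(R/\kappa)+C.$$

*Proof.* If $\Sigma$ is constant, then $W$ does not depend on $w$, and $\mathbb E\mathcal F_R=0$. Otherwise, by (3.3), some loop $w$ at $0$ makes $I(W,w)-I(W,0)$ a nondegenerate Gaussian. Then
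$$\mathbb E\mathcal F_1\ge\mathbb E\big(\mathcal A(W,w)-\mathcal A(W,0)\big)_+>0.$$

For the inequality we use shear invariance, as in [BCK]. Adding $sz/R$ to all paths preserves (3.3). Thus $\mathcal G^z_R$ is stochastically dominated by $\mathcal G^0_R-(|z|^2-8|z|)/2R$, and
$$\mathbb E\mathcal Z_{R,\kappa}\le C(R/\kappa)^{r/2}\,\mathbb Ee^{\kappa\mathcal G_R^0}.$$
The variable $\mathcal G_R^0$ is a supremum of Gaussians of variance $R\Sigma(0)$. Gaussian concentration [BLM, Chapter 5] gives
$$\log\mathbb Ee^{\kappa\mathcal G^0_R}\le\kappa\,\mathbb E\mathcal G_R^0+\tfrac12\kappa^2R\,\Sigma(0).$$
Finally, join both ends of a path to $0$ by segments of unit duration. By (3.2) with $R=1$, this gives $\mathbb E\mathcal G^0_R\le\mathbb E\mathcal F_{R+2}+C$. ∎

## 4. The expansion of the volume entropy

In this section we prove Theorem B. Replacing $q$ by $-q$ does not change $\Sigma$, so we take $\varepsilon>0$. For a metric $g$ and a lift $\tilde y\in G$ of $y$, put
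$$D(y,Z)=d_{\tilde g}(\tilde yo,\tilde ye^Zo).$$

### 4.1. The lower bound

**Lemma 4.1.** *For every metric $g$ and every $L>0$, we have $h(g)\ge h_0L/\mathbb ED(\cdot,LH)$.*

*Proof.* Let $d=\mathbb ED(\cdot,LH)$. The triangle inequality gives $\mathbb ED(\cdot,jLH)\le jd$. Fix $\delta>0$. By Markov's inequality, there are $y$ and a set $K'\subset K$ of measure at least $\delta/(1+\delta)$ such that $D(yk,jLH)\le(1+\delta)jd$ for $k\in K'$.

The points $\tilde yke^{jLH+Z}o$ with $k\in K'$ and $|Z|\le1$ fill a volume at least $c_\delta e^{h_0jL}$. They lie in a $\tilde g$-ball of radius $(1+\delta)jd+C$. Let $j\to\infty$ and then $\delta\to0$. ∎

Let $g=g_0+q$ with $\|q\|_{C^0}\le\delta/2$, and let $w:[0,L]\to\mathfrak a$ vanish at both ends. The curve $\tilde ye^{tH+w(t)}o$ has velocity $H+\dot w$. Using $|v|_g\le\frac12(1+|v|_g^2)$ and $\int\dot w=0$, we get
$$D(y,LH)\le L\Big(1+\bar q+\frac{\|q\|_{C^0}^2}{\delta}\Big)+\int_0^Lf(ye^{tH+w(t)})\,dt+\frac{1+\delta}2\int_0^L|\dot w|^2.\tag{4.1}$$

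Apply this to $\varepsilon q$, with $T^{-3/2}=\varepsilon/(1+\delta)$ and $L=RT$. Rescaling time by $T$ and optimizing over $w$ gives
$$\frac{\mathbb ED(\cdot,LH)}L\le1+\varepsilon\bar q+C_\delta\varepsilon^2-\frac{\varepsilon^{4/3}}{(1+\delta)^{1/3}}\,\frac{\mathbb E\mathcal F_R(W_T)}R.$$
Since $R$ and $\delta$ are arbitrary, Lemmas 3.2 and 4.1 yield
$$\liminf_{\varepsilon\downarrow0}\ \varepsilon^{-4/3}\Big(\frac{h(g_0+\varepsilon q)}{h_0}-1+\varepsilon\bar q\Big)\ge\mathcal E(q).\tag{4.2}$$

### 4.2. The upper bound

Now let $g=g_0+\varepsilon q$. Fix $\delta\in(0,\frac12]$. Fix $\theta,c_0>0$ such that $\alpha(H+Z)\ge c_0$ for all positive roots $\alpha$ and all $|Z|\le2\theta$. Define
$$\mathcal M_L(y)=\sup_w\Big\{-\varepsilon\int_0^Lf(ye^{tH+w(t)})\,dt-\frac{1-\delta}2\int_0^L|\dot w|^2\Big\},$$
where $w$ ranges over the $\theta$-Lipschitz paths in $\mathfrak a$ with $|w(0)|\le4L$. We first show that a geodesic gains little by leaving the flat.

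**Lemma 4.2.** *For small $\varepsilon$, all $Z\in\mathfrak a^+$, and $L=|Z|$,*
$$D(y,Z)\ge\langle H,Z\rangle+\varepsilon\bar qL-\mathcal M_L(y)-C_\delta\varepsilon^2L.$$

*Proof.* Parametrize a minimizing $\tilde g$-geodesic by $g_0$-arclength on $[0,L']$, where $L\le L'\le(1+C\varepsilon)L$. Write it in Iwasawa coordinates as
$$\tilde y\,n(t)e^{A(t)}o,\qquad n(t)\in N,\quad A(t)=tH+w(t).$$
In the frame $\tilde yne^A$ its velocity is $H+\dot w+\nu$. Here $\nu\perp\mathfrak a$ is the $\mathfrak p$-part of $\mathrm{Ad}(e^{-A})(n^{-1}\dot n)$.

Put $\varrho=|\dot w+\nu|\le2$. Unit speed gives $\varrho^2=2-2\langle\dot A,H\rangle$, so $L'=\langle H,Z\rangle+\frac12\int\varrho^2$. Expanding the $g$-length, we obtain
$$D(y,Z)\ge\langle H,Z\rangle+\frac12\int\varrho^2+\varepsilon\bar qL+\varepsilon\int_0^Lf(yne^A)-C\varepsilon\int\varrho-C\varepsilon^2L.\tag{4.3}$$

We now use Lipschitz truncation, as in [AF]. Extend $\varrho$ by zero and $w$ by constants to $\mathbb R$. Let $\mathcal B$ be the union of the open intervals on which the mean of $\varrho$ exceeds $\theta$. The maximal inequality gives $|\mathcal B|\le C\int\varrho^2$.

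Replace $w$ by its affine interpolation on each component of $\mathcal B$. The resulting path $\tilde w$ is $\theta$-Lipschitz and satisfies $|\tilde w|\le4L$ and $\int|\dot{\tilde w}|^2\le\int\varrho^2$.

For $t\notin\mathcal B$ and $s\le t$, we have $\alpha(A(t)-A(s))\ge c_0(t-s)$. The path $s\mapsto e^{-A(t)}n(s)e^{A(t)}$ therefore has speed at most $Ce^{-c_0(t-s)}\varrho(s)$. Hence
$$|f(yn(t)e^{A(t)})-f(ye^{A(t)})|\le C\int_0^te^{-c_0(t-s)}\varrho(s)\,ds.$$
It follows that
$$\int_0^Lf(yne^A)=\int_0^Lf(ye^{tH+\tilde w})+O\Big(\int(\varrho+\varrho^2)\Big).$$
Insert this in (4.3) and use $C\varepsilon\int(\varrho+\varrho^2)\le\frac\delta2\int\varrho^2+C_\delta\varepsilon^2L$. ∎

By polar integration, $h(g)\le s$ whenever
$$\int_{\mathfrak a^+}e^{h_0\langle H,Z\rangle}\,\mathbb Ee^{-sD(\cdot,Z)}\,dZ<\infty.$$
For $s=h_0+O(\varepsilon)$, we have $sD\ge h_0D+(s-h_0)|Z|-C\varepsilon^2|Z|$. Since $|\mathcal M_L|\le C\varepsilon L$, Lemma 4.2 gives
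$$h(g)\le h_0(1-\varepsilon\bar q)+C_\delta\varepsilon^2+\limsup_{L\to\infty}\frac1L\log\mathbb Ee^{h_0\mathcal M_L}.\tag{4.4}$$

**Lemma 4.3.** *Let $T^{-3/2}=\varepsilon/(1-\delta)$. For $R\ge1$, $0<\kappa\le1$, and sufficiently small $\varepsilon$,*
$$\limsup_{L\to\infty}\frac1L\log\mathbb Ee^{h_0\mathcal M_L}\le\frac{h_0\,\varepsilon^{4/3}}{(1-\delta)^{1/3}}\cdot\frac{\log\big(C\,\mathbb E\mathcal Z_{R,\kappa}(W_T)\big)}{\kappa R},$$
*where $C$ is independent of $R,\kappa,\varepsilon$.*

*Proof.* Extending paths by constants, we may take $L=JRT$ with $J\in\mathbb N$. Let $B^z(y)$ be the supremum of $\mathcal A(W^y_T,w)$ over $\theta T$-Lipschitz paths with $|w(0)|\le1$ and $|w(R)-z|\le1$. Rounding a path to $\mathbb L$ at the times $jRT$ gives
$$\frac{T\mathcal M_L(y)}{1-\delta}\le\max_{(z_j)}\sum_{j=0}^{J-1}B^{z_{j+1}-z_j}(ye^{jRTH+z_j}).$$
The maximum is over sequences in $\mathbb L$ with $|z_0|\le4L+1$ and $|z_{j+1}-z_j|\le2\theta RT$. We claim that each such sequence satisfies
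$$\mathbb E\prod_je^{\kappa B^{z_{j+1}-z_j}(ye^{jRTH+z_j})}\le\prod_jC\,\mathbb Ee^{\kappa\mathcal G_R^{z_{j+1}-z_j}(W_T)}.\tag{4.5}$$

Translate $y$ so that the last factor is $F_1(y)=e^{\kappa B^z(y)}$, and let $F_0$ be the product of the others. Then $F_0$ involves only values $f(ye^{-tH+w})$ with $t\ge0$ and $|w|\le2\theta t+1$. For $u$ in a fixed compact neighborhood $\Omega$ of the identity in $N^-$, replacing $y$ by $yu$ changes such a value by at most $Ce^{-c_0t}$. Thus $F_0(yu)\le CF_0(y)$.

Next put $F_2(y)=e^{\kappa\mathcal G^z_R(W_T^y)}$. Let $p=ke^{w_0}n$ with $k\in K_0$, $|w_0|\le1$, and $n$ in a fixed compact neighborhood of the identity in $N$. If $|w|\le\theta t+1$, then
$$|f(ype^{tH+w-w_0})-f(ye^{tH+w})|\le Ce^{-c_0t}.$$
Translating paths by $-w_0$ shows that $F_1(y)\le CF_2(yp)$.

The product map $N^-\times K_0e^{\mathfrak a}N\to G$ is a diffeomorphism onto an open set. Averaging over $p$ therefore gives $\int_\Omega F_1(yu)\,du\le C\,\mathbb EF_2$ for every $y$. Normalizing $\Omega$ to have measure one, we get
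$$\mathbb E[F_0F_1]=\mathbb E\int_\Omega F_0(yu)F_1(yu)\,du\le C\,\mathbb EF_0\,\mathbb EF_2.$$
This proves (4.5) by induction.

Summing (4.5) over all sequences gives
$$\mathbb Ee^{\kappa T\mathcal M_L/(1-\delta)}\le CL^r\big(C\,\mathbb E\mathcal Z_{R,\kappa}(W_T)\big)^J.$$
Once $\kappa T\ge h_0$, the lemma follows from Jensen's inequality. ∎

*Proof of Theorem B.* First take $R=\kappa=1$ and $\delta=\frac12$. The constants above are uniform for $\|q\|_{C^m}\le1$. So (4.4) and Lemmas 3.2 and 4.3 show that every sufficiently small tensor $q$ satisfies
$$h(g_0+q)\le h_0(1-\bar q)+C\|q\|_{C^m}^{4/3}.\tag{4.6}$$
Together with (4.2), this proves $\mathcal E(q)<\infty$.

Now use (4.4) and Lemma 4.3 with general parameters. Let $\varepsilon\to0$, $R\to\infty$, $\kappa\to0$, and $\delta\to0$, in this order. Lemmas 3.2 and 3.3 show that the upper limit of the expression in (4.2) is at most $\mathcal E(q)$. ∎

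## 5. The deformations without a cusp

In this section we classify the tensors of zero variance. The main step is to show that a square integrable solution of $H\phi=f$ is affine in the tangent vector.

**Proposition 5.1.** *If $\sigma^2(f)=0$, then $f(y)=\frac12(\mathcal L_\eta g_0)_y(H,H)$ for a smooth vector field $\eta$. If moreover $q$ is pointwise a multiple of $g_0$, then $f=0$.*

*Proof.* By (2.3), the functions
$$-\frac1L\int_0^L\int_0^t\pi(a_s)f\,ds\,dt$$
are bounded in $L^2(Y)$. A weak limit $\phi$ is $K_0$-invariant and solves $H\phi=f$.

**Step 1. The solution is $K$-finite.** Fix a root triple. Decompose $L^2(Y)$ as a direct integral of irreducible representations of $\mathrm{SL}_2(\mathbb R)\times e^{\mathbb RH'}$. The trivial representation of $\mathrm{SL}_2(\mathbb R)$ has only weight zero. Any other has an orthonormal basis $e_j$, indexed by a progression of step $2$, with
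$$\Theta e_j=ij\,e_j,\qquad H_\alpha e_j=b_{j+1}e_{j+2}-b_{j-1}e_{j-2},\qquad b_j=\tfrac12\sqrt{j^2+\lambda}.$$
Here $\lambda$ is real, and $b_{j+1}\ne0$ if both $j$ and $j+2$ occur. The element $H'$ acts by an imaginary scalar.

The $\Theta$-weights of $f$ have absolute value at most $4$. So, in almost every component, the coefficients of $\phi$ satisfy
$$b_{j+1}\phi_{j+2}=b_{j-1}\phi_{j-2}+i\zeta\phi_j\qquad(|j|>4)$$
for some real $\zeta$. For $x_j=\sqrt j\,\phi_j$ and large $j$, this gives
$$\binom{x_{j+2}}{x_{j+4}}=\left[\begin{pmatrix}1&2i\zeta/j\\2i\zeta/j&1\end{pmatrix}+O(j^{-2})\right]\binom{x_{j-2}}{x_j}.$$
The matrix preserves norms up to a factor $1+O(j^{-2})$. So these vectors are either eventually zero or bounded away from zero. The second case contradicts $\sum|x_j|^2/j<\infty$.

Running the recurrence downward gives $\phi_j=0$ for $j>4$. The same argument applies for $j<-4$. Thus $\prod_{|j|\le4}(\Theta-ij)\phi=0$, and $\phi$ is $K$-finite by (F).

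**Step 2. The solution has degree at most one.** There is a unique harmonic polynomial $\Phi$, with values in the span of $\pi(K)\phi$, such that $\Phi(kH)=\pi(k)\phi$. It is $K$-equivariant, and
$$\pi(v)\Phi(v)=\tfrac12q(v,v)-\bar q\qquad(v\in KH).\tag{5.1}$$
Project onto an irreducible summand of $L^2(Y)$, where $K$-finite vectors are smooth. Suppose the projection of $\Phi$ has top homogeneous part $\Phi_d\ne0$ with $d\ge2$. By (P), $\pi(x)\Phi_d(x)=0$ for every $x\in\mathcal N$.

Choose $x$ with $[[x,\bar x],x]=2x$, and put $\psi=\Phi_d(x)$. Equivariance gives $\pi([x,\bar x])\psi=2d\,\psi$. Since $\pi(x)\psi=0$ and $\pi(x)^*=-\pi(\bar x)$,
$$2d\|\psi\|^2=\langle\pi(x)\pi(\bar x)\psi,\psi\rangle=-\|\pi(\bar x)\psi\|^2.$$
Hence $\psi=0$. By $K_{\mathbb C}$-equivariance, $\Phi_d$ vanishes on $\mathcal N$. As it is harmonic, it is zero, a contradiction.

**Step 3. Conclusion.** We now have $\Phi(v)=\Phi_0+\langle\eta,v\rangle$ for an $L^2$ vector field $\eta$. By (5.1) and (P), the linear term $\pi(v)\Phi_0$ vanishes, and $q-\mathcal L_\eta g_0$ takes values in the $K$-invariant quadratic forms. This gives the formula for $f$.

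The operator $\eta\mapsto\mathcal L_\eta g_0$, taken modulo invariant forms, has injective symbol. Indeed, the nonzero eigenvalues of a symmetric product $\xi\odot\eta$ are simple, while those of an invariant form are not. So $\eta$ is smooth.

If $q$ is pointwise a multiple of $g_0$, the right side of (5.1) is independent of $v$. Step 2 then also excludes $d=1$. Averaging (5.1) over $KH$ gives $f=0$. ∎

*Proof of Theorem C.* Since $\Sigma\to0$ at infinity in $H^\perp\ne0$, Lemma 3.3 shows that $\mathcal E(q)=0$ if and only if $\sigma^2(f)=0$. In that case Proposition 5.1 supplies $\eta$. If we have passed to a finite normal cover, averaging makes $\eta$ descend.

Conversely, if $\eta$ exists, then $f=H\langle\eta,H\rangle$ has zero variance. The last assertion follows from (P). ∎

*Proof of Corollary D.* Rank one is covered by Theorem 2. In higher rank, take a finite normal cover $M_1\times\dots\times M_j$ with irreducible factors. Choose a smooth function on $M$ whose lift is not a sum of functions that each omit a variable. Subtract its mean in each variable in turn. The result $\varphi$ is nonzero and descends to $M$.

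Let $q=\varphi g_0$. Apply the decay of matrix coefficients in the factor where $Z$ is largest. This shows that $\langle\pi(e^Z)f,f\rangle$ decays exponentially in $|Z|$, so $\Sigma\to0$ along $H^\perp$. Proposition 5.1 gives $\Sigma(0)>0$. Hence $\mathcal E(q)>0$, and Theorem B applies. ∎

## 6. Stability with the optimal exponent

In this section $X$ is irreducible and $r\ge2$. Let $U$ range over an orthonormal basis of $\mathfrak a$, and define
$$V(q)=\sum_U\int_0^1\sigma^2\big(f-\pi(e^{\tau U})f\big)\,d\tau.$$
We first show that $V$ is coercive, and then use this to shorten geodesics.

### 6.1. Coercivity of the variance

**Proposition 6.1.** *Every normalized $q$ satisfies $V(q)\ge c\|q\|^2_{H^{-1/2}}$.*

The high frequency part of the proof reduces to an algebraic statement. For $\xi\in\mathfrak p$, let $\xi_{\mathfrak a}$ be its projection to $\mathfrak a$. Put
$$\omega(\xi)=|\xi_{\mathfrak a}|^2\sum_P\langle\xi,P\rangle^4,$$
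where the sum is over the root triples.

**Lemma 6.2.** *Let $0\ne\xi\in\mathfrak p$, and let $Q$ be a complex symmetric bilinear form on $\mathfrak p$ with $Q(\xi,\cdot)=0$. Suppose that $Q(kH,kH)=0$ whenever $\langle\xi,kH\rangle=0$ and $\omega(k^{-1}\xi)>0$. Then $Q=0$.*

*Proof.* Put $\beta(k)=\langle\xi,kH\rangle$ and $\phi(k)=Q(kH,kH)/\beta(k)$.

By Kostant's convexity theorem [Ko], the projection of $K\xi$ to $\mathfrak a$ is the convex hull of a nonzero Weyl orbit. By irreducibility it contains a neighborhood of $0$. Fix a root triple. There is therefore a nonempty open set of $k$ for which
$$|\langle\xi,kH'\rangle|<\tfrac12\alpha(H)\,|\langle\xi,kH_\alpha\rangle|$$
and $k^{-1}\xi$ has a nonzero component in $\ker\alpha$.

That component is constant along the circle $ke^{t\Theta}$. On this circle, $\beta$ is a trigonometric polynomial of degree one in $2t$ with two simple zeros. Its derivative is a nonzero multiple of $\langle\xi,ke^{t\Theta}P\rangle$, so $\omega>0$ at both zeros.

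The numerator of $\phi$ has degree at most two in $2t$ and vanishes at these zeros. So $\phi$ has degree at most one, that is,
$$\Theta(\Theta^2+4)\phi=0.$$
By analyticity this holds wherever $\beta\ne0$.

By (F), $\phi$ agrees locally with a matrix coefficient of a finite dimensional representation of the universal cover of $K$. The identity $\beta\phi=Q(kH,kH)$ continues analytically. So $\phi$ extends to a $K$-finite function on $K/K_0$. There is thus a harmonic polynomial $\Phi$ with
$$\langle\xi,v\rangle\Phi(v)=Q(v,v)\qquad(v\in KH).$$

Suppose $\Phi$ has degree $d\ge2$. Then $\langle\xi,\cdot\rangle\Phi_d$ vanishes on $\mathcal N$ by (P). The irreducible components of $\mathcal N$ are $K$-stable, and $K\xi$ spans $\mathfrak p$. So no nonzero component lies in $\xi^\perp$. Hence $\Phi_d$ vanishes on $\mathcal N$, a contradiction.

By (P), the polynomial $Q(v,v)-\langle\xi,v\rangle\Phi(v)$ is now a multiple of $|v|^2-1$. It vanishes at $0$, so it is zero. Thus $Q=\xi\odot\eta$ for some $\eta$, and $Q(\xi,\cdot)=0$ forces $\eta=0$. ∎

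*Proof of Proposition 6.1.* The Casimir operator acts on symmetric tensors as $\nabla^*\nabla$ plus a term of order zero. It commutes with trace, divergence, and $\pi(G)$. So its finite dimensional eigenspaces decompose the normalized tensors and are orthogonal for $V$.

If $V(q)=0$, then $\Sigma$ is constant. By Lemma 3.3 and Theorem C, $q=\mathcal L_\eta g_0+cg_0$. A normalized tensor is $L^2$-orthogonal to both terms, so $q=0$. Thus $V$ is positive definite on the normalized tensors in each eigenspace.

It remains to exclude a sequence of normalized eigentensors with $\|q\|_2=1$, eigenvalues $\Lambda^2\to\infty$, and $\Lambda V(q)\to0$.

**Step 1. Decay at scale $1/\Lambda$.** Consider Casimir eigenfunctions $\psi,\psi'$ on $Y$ with eigenvalue $\Lambda^2$ and with $K$-types in a fixed finite set. On such functions, elements of $\mathfrak k$ have norm $O(1)$ and elements of $\mathfrak p$ have norm $O(\Lambda)$. Also $\|\psi\|_{C^l}\le C\Lambda^C\|\psi\|_2$.

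For a root triple put $b=\alpha(H)$. The identity $\mathrm{Ad}(a_t)\Theta=\cosh(bt)\Theta+\sinh(bt)P$ gives
$$\langle\pi(a_t)\psi,P\psi'\rangle=-\frac{\langle\pi(a_t)\Theta\psi,\psi'\rangle}{\sinh bt}-\coth(bt)\,\langle\pi(a_t)\psi,\Theta\psi'\rangle.$$
Apply this twice, using
$$\Theta P^3=P\big(\Theta P^2+[\Theta,P]P\big)+[[\Theta,P],P]P.$$
Together with the trivial bound and (2.1), this yields
$$\frac{|\langle\pi(a_t)\psi,P^4\psi'\rangle|}{\|\psi\|_2\|\psi'\|_2}\le\begin{cases}C\Lambda^4(1+\Lambda^2t^2)^{-1},&|t|\le1,\\ C\min(\Lambda^2,\Lambda^Ce^{-c|t|}),&|t|\ge1.\end{cases}\tag{6.1}$$
In particular, $|\sigma(\psi,P^4\psi')|\le C\Lambda^3\|\psi\|_2\|\psi'\|_2$. By (2.1) alone, $\sigma^2(\psi)\le C\log\Lambda\,\|\psi\|_2^2$. Since $UP^4Uf=P^4U^2f+[U,P^4]Uf$, we obtain
$$\sigma^2(P^4Uf)+\sigma^2(UP^4Uf)\le C\Lambda^{11}.$$

The group $\pi(e^{\tau U})$ is unitary for $\sigma$, and
$$\int_0^1|1-e^{i\tau x}|^2d\tau\ge \frac{cx^2}{1+x^2}.$$
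The spectral theorem and the Cauchy–Schwarz inequality give
$$|\sigma(Uf,P^4Uf)|\le CV(q)^{1/2}\Lambda^{11/2}=o(\Lambda^5).\tag{6.2}$$

**Step 2. The limit.** Let $X_j$ be an orthonormal basis of $\mathfrak p$. On the eigenfunctions above, the operators $-iX_j/\Lambda$ commute asymptotically, and the sum of their squares tends to $1$.

Pass to a matrix valued semiclassical defect measure [Z, Chapter 5] and integrate out $Y$. Diagonalize its density and average over $K$. We obtain a $K$-invariant probability measure $\mu$ on pairs $(\xi,Q)$, with $\xi\in\mathfrak p$ a unit vector and $Q$ a complex symmetric form of norm one. Along a subsequence, every polynomial $p$ satisfies
$$\big\langle p(-iX/\Lambda)f,f\big\rangle\longrightarrow\frac14\int p(\xi)|Q(H,H)|^2d\mu.$$
The equation $\operatorname{div}q=0$ gives $Q(\xi,\cdot)=0$ almost everywhere. Taylor expansion of $\pi(a_{s/\Lambda})$ shows that
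$$\Lambda^{-6}\sum_{U,P}\langle\pi(a_{s/\Lambda})Uf,P^4Uf\rangle\longrightarrow\Psi(s):=\frac14\int e^{is\langle\xi,H\rangle}\omega(\xi)|Q(H,H)|^2d\mu.$$

By (6.1), (6.2), and dominated convergence, $\Psi$ is integrable and $\int\Psi=0$. So $\Psi$ is the Fourier transform of a measure whose density is continuous and vanishes at $0$. By $K$-invariance and Fatou's lemma, almost every $(\xi,Q)$ satisfies
$$\liminf_{\delta\to0}\frac1\delta\int_{\{k:\,|\langle\xi,kH\rangle|<\delta\}}\omega(k^{-1}\xi)\,|Q(kH,kH)|^2\,dk=0.$$
Zeros of $\langle\xi,kH\rangle$ at which $\omega(k^{-1}\xi)>0$ are regular. Hence $Q(kH,kH)$ vanishes at all of them. Lemma 6.2 gives $Q=0$, a contradiction. ∎

### 6.2. Proof of Theorem A

Let $q\ne0$ be normalized and put $b=\|q\|_{C^{l+1}}$. Since $K$ acts irreducibly on $\mathfrak p$, we have $\bar q=0$. Also
$$\mathrm{Vol}(g_0+q)=\mathrm{Vol}(g_0)\big(1+O(b^2)\big).$$
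The upper bound now follows from (4.6).

By Proposition 6.1, some basis vector $U$ satisfies
$$s^2:=\int_0^1\sigma^2\big(f-\pi(e^{\tau U})f\big)\,d\tau\ge c\|q\|_{H^{-1/2}}^2.$$
We have $s\le Cb$. If $m$ is large and $\|q\|_{C^m}\le1$, interpolation gives $b\le Cs^{19/20}$. Put
$$T=s^{-2/3},\qquad w(t)=\big(1-|1-2t/T|\big)U,\qquad\Delta(y)=\int_0^T\big(f-\pi(e^{w(t)})f\big)(ya_t)\,dt.$$

For fixed $x\in\mathbb R$, Lemma 3.1(2) applies to $xT\Delta$. Indeed, we may take
$$\lambda=C|x|Tb\le C|x|T^{-17/40}\le T^{-2/5}$$
when $s$ is small. Since $T^3s^2=1$, it gives $\mathbb Ee^{xT\Delta}\to e^{x^2/2}$ as $s\to0$, uniformly in $q$. So, if $\varepsilon_0$ is small, the probability that $T\Delta>5$ is bounded below.

Use (4.1) with $\delta=1$, choosing at each $y$ the better of the two paths $0$ and $w$. As $\int|\dot w|^2=4/T$,
$$\frac{\mathbb ED(\cdot,TH)}T\le1+b^2-\frac1T\,\mathbb E\Big(\Delta-\frac4T\Big)_+\le1+b^2-cs^{4/3}.$$
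By Lemma 4.1,
$$\mathrm{Ent}(g_0+q)-\mathrm{Ent}(g_0)\ge cs^{4/3}-Cb^2.$$
The last term is $O(s^{19/10})$ and is absorbed for small $\varepsilon_0$. Since $s\ge c\|q\|_{H^{-1/2}}$, the theorem follows. ∎

## References

[AF] E. Acerbi and N. Fusco, *Semicontinuity problems in the calculus of variations*, Arch. Rational Mech. Anal. 86 (1984).

[BCK] Y. Bakhtin, E. Cator, and K. Khanin, *Space-time stationary solutions for the Burgers equation*, J. Amer. Math. Soc. 27 (2014).

[BCG1] G. Besson, G. Courtois, and S. Gallot, *Entropies et rigidités des espaces localement symétriques de courbure strictement négative*, Geom. Funct. Anal. 5 (1995).

[BCG2] G. Besson, G. Courtois, and S. Gallot, *Minimal entropy and Mostow's rigidity theorems*, Ergodic Theory Dynam. Systems 16 (1996).

[BLM] S. Boucheron, G. Lugosi, and P. Massart, *Concentration Inequalities*, Oxford University Press, 2013.

[CF] C. Connell and B. Farb, *Minimal entropy rigidity for lattices in products of rank one symmetric spaces*, Comm. Anal. Geom. 11 (2003).

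[CDS] C. Croke, N. Dairbekov, and V. Sharafutdinov, *Local boundary rigidity of a compact Riemannian manifold with curvature bounded above*, Trans. Amer. Math. Soc. 352 (2000).

[E] D. Ebin, *The manifold of Riemannian metrics*, Proc. Sympos. Pure Math. 15 (1970).

[F] L. Flaminio, *Local entropy rigidity for hyperbolic manifolds*, Comm. Anal. Geom. 3 (1995).

[GKL] C. Guillarmou, G. Knieper, and T. Lefeuvre, *Geodesic stretch, pressure metric and marked length spectrum rigidity*, Ergodic Theory Dynam. Systems 42 (2022).

[GK] V. Guillemin and D. Kazhdan, *Some inverse spectral results for negatively curved 2-manifolds*, Topology 19 (1980).

[J] H. C. Jang, *Entropy stability for products of negatively curved symmetric spaces*, arXiv preprint (2024).

[KKPW] A. Katok, G. Knieper, M. Pollicott, and H. Weiss, *Differentiability and analyticity of topological entropy for Anosov and geodesic flows*, Invent. Math. 98 (1989).

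[KS] D. Kelmer and P. Sarnak, *Strong spectral gaps for compact quotients of products of PSL(2,R)*, J. Eur. Math. Soc. 11 (2009).

[KA] A. Kerstein and W. Ashurst, *Propagation rate of growing interfaces in stirred fluids*, Phys. Rev. Lett. 68 (1992).

[KM] D. Kleinbock and G. Margulis, *Bounded orbits of nonquasiunipotent flows on homogeneous spaces*, Amer. Math. Soc. Transl. 171 (1996).

[KMi] D. Kleinbock and S. Mirzadeh, *Dimension estimates for the set of points with non-dense orbit in homogeneous spaces*, Math. Z. 295 (2020).

[Kn] G. Knieper, *The uniqueness of the maximal measure for geodesic flows on symmetric spaces of higher rank*, Israel J. Math. 149 (2005).

[Ko] B. Kostant, *On convexity, the Weyl group and the Iwasawa decomposition*, Ann. Sci. École Norm. Sup. 6 (1973).

[KR] B. Kostant and S. Rallis, *Orbits and representations associated with symmetric spaces*, Amer. J. Math. 93 (1971).

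[Ma] A. Manning, *Topological entropy for geodesic flows*, Ann. of Math. 110 (1979).

[MK] J. Mayo and A. Kerstein, *Scaling of Huygens-front speedup in weakly random media*, Phys. Lett. A 372 (2007).

[Me] L. Merlin, *Minimal entropy for uniform lattices in product of hyperbolic planes* (2016).

[R] Y. Ruan, *The Cayley hyperbolic space and volume entropy rigidity*, arXiv:2203.14418.

[Se] J. Sekiguchi, *Remarks on real nilpotent orbits of a symmetric pair*, J. Math. Soc. Japan 39 (1987).

[So] A. Song, *Entropy and stability of hyperbolic manifolds*, Geom. Funct. Anal. (2025).

[Z] M. Zworski, *Semiclassical Analysis*, American Mathematical Society, 2012.
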